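# Murphy's law for Gorenstein singularities of dimension zero, one and two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every singularity of finite type over $\mathbb Z$ is, up to smooth parameters, the versal deformation space of an Artinian Gorenstein algebra, of a reduced Gorenstein curve singularity, and of a normal Gorenstein surface singularity. The surface case answers a question of Vakil. The Artinian case shows that Hilbert schemes of points satisfy Murphy's law, which was known only up to retraction. The curve case gives integral projective curves that do not lift to characteristic zero.

## 1. Introduction

A *singularity type* is a class of pointed schemes of finite type over $\mathbb Z$ under the equivalence generated by smooth pointed morphisms. A moduli problem satisfies *Murphy's law* if every singularity type occurs on it [V]. For isolated singularities, the best previous results known to me are as follows.

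* **Dimensions three and two.** Vakil [V] proved Murphy's law for isolated normal Cohen–Macaulay threefold singularities. He asked whether it holds for isolated Cohen–Macaulay surface singularities [V, §2].
* **Dimension one.** Erman [E] proved it for the $\mathbb G_m$-equivariant deformations of curve singularities, but not for all deformations. The existence of nonliftable singular curves is recorded as a well-known problem in [La].
* **Dimension zero.** Erman [E] proved it for Hilbert function strata and asked whether it holds for Hilbert schemes of points [E, Question 1.1]. Jelisiejew [J] proved it *up to retraction* for points in $\mathbb A^{16}$: some open subset of the Hilbert scheme retracts onto a scheme of the prescribed type. This does not determine the singularity of the Hilbert scheme itself.

Let $k$ be an algebraically closed field. Put $\Lambda=k$ in characteristic $0$ and $\Lambda=W(k)$ in characteristic $p$. Deformations are taken over Artinian local $\Lambda$-algebras with residue field $k$. For a graded Gorenstein algebra $R$, the integer $a(R)$ is defined by $\omega_R\cong R(a(R))$.

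**Theorem.** *Let $Z$ be a scheme of finite type over $\mathbb Z$, let $z\in Z(k)$, and let $\delta\in\{0,1,2\}$. There is a standard graded Gorenstein $k$-algebra $R$ of dimension $\delta$, smooth away from the vertex and with $a(R)=4-\delta$, such that the hull $\mathcal H$ of the functor of all deformations of $R$ satisfies*
$$\mathcal H[[u_1,\dots,u_i]]\cong\widehat{\mathcal O}_{Z_\Lambda,z}[[v_1,\dots,v_j]]$$
*as $\Lambda$-algebras, for some $i,j$.*

**Corollary.**

1. *Murphy's law holds for normal Gorenstein surface singularities.*
2. *Murphy's law holds for reduced Gorenstein curve singularities and for integral projective Gorenstein curves. For every prime $p$ and every $e\ge1$, some integral projective Gorenstein curve over $\overline{\mathbb F}_p$ lifts to $W_e(\overline{\mathbb F}_p)$ but to no Artinian base in which $p^e\neq0$.*
3. *Murphy's law holds for $\coprod_{\nu,\ell}\operatorname{Hilb}^\ell(\mathbb A^\nu_{\mathbb Z})$, already at Gorenstein algebras with Hilbert function of the form $(1,\nu,h,\nu,1)$.*

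In contrast with [J], the embedding dimension here depends on $(Z,z)$.

### Method

The construction in §2 loosely follows Knudsen's treatment of stabilization [K], generalized by Ile [Ile]. In the hull of a pointed node, the parameters are the coordinates of the marked point. Knudsen replaces the marked point by a module presented by a matrix factorization, whose dual commutes with base change. Taking $\operatorname{Proj}\operatorname{Sym}$ then gives a better behaved object with the same deformations.

In §2 we use analogous steps to prescribe deformation spaces. We realize $(Z,z)$ as the deformation space of a marked point on a rigid configuration. We then absorb the markings into a smooth variety by matrix factorizations and $\operatorname{Proj}\operatorname{Sym}$.

The rest of the proof lowers the dimension without changing the singularity type. Adjoining quadrics to a Gorenstein cone raises its $a$-invariant, while the degrees in the first steps of the resolution of the universal section, the diagonal, stay bounded. This gap lets us pass to a Veronese subring with $a=4-\delta$ (§§3–5). For that value of $a$, deformations of positive weight contribute only smooth parameters (§6).

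Several other ideas are borrowed. Encoding equations by incidences goes back to von Staudt and Mnëv, and blowing up a configuration is as in [V]. The use of weights follows Pinkham and [J]. Earlier results on the homology of Veronese rings related to §5 are in [W] and [APPRV]. We use neither Mnëv's theorem nor Vakil's.

### Conventions and standard facts

Throughout, $A'\to A$ is a small extension with kernel $(\varepsilon)\cong k$. A morphism of deformation problems is *smooth* if every lifting to $A'$ of the image of an object over $A$ comes from a lifting of that object.

All our deformation problems have hulls by [S1], and a smooth morphism makes the hull of the source a power series ring over the hull of the target. A problem *has type $Z$* if its hull satisfies the isomorphism in the Theorem. Smooth morphisms preserve this property in both directions.

We write $\operatorname{Def}^{gr}$ for graded deformations, with $A$ in degree zero. We write $\mathbb L$ for the cotangent complex, $\mathbb L_B=\mathbb L_{B/k}$, $T^i(B,N)=\operatorname{Ext}^i_B(\mathbb L_B,N)$, and $T^i(B)=T^i(B,B)$. Tensor products with cotangent complexes are derived.

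**(F1)** [Ill, III.2 and IV.2] Let $B_A\to S_A$ be a map of flat $A$-algebras with special fibre $B\to S$.

* The obstruction to lifting $B_A$ lies in $T^2(B)$. If it vanishes, the liftings form a torsor under $T^1(B)$.
* Given liftings of both algebras, the obstruction to lifting the map lies in $T^1(B,S)$.
* Given a lifting $B'$ of $B_A$, the obstruction to lifting $S_A$ to an $A'$-flat $B'$-algebra lies in $\operatorname{Ext}^2_S(\mathbb L_{S/B},S)$.

These classes are natural. For graded deformations one uses the weight zero parts.

**(F2)** [An, Ch. XV] For $C=E/\mathfrak a$ and a $C$-module $N$, there is a natural exact sequence
$$\textstyle\bigwedge^2(\mathfrak a/\mathfrak a^2)\otimes_C N\to\operatorname{Tor}^E_2(C,N)\to H_2(\mathbb L_{C/E}\otimes_C N)\to0 .$$
Also $H_0(\mathbb L_{C/E})=0$ and $H_1(\mathbb L_{C/E})=\mathfrak a/\mathfrak a^2$.

**(F3)** Graded local duality [GW]: if $S$ is graded Gorenstein of dimension $\delta$ and $N$ is a finitely generated graded module, then $\operatorname{Ext}^i_S(N,S)_w$ is dual to $H^{\delta-i}_{S_+}(N)_{a(S)-w}$.

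## 2. From a marked point to a smooth variety

**Proposition 2.1.** *There is a smooth connected projective variety $X$ of dimension $n\ge3$ such that $\operatorname{Def}(X)$ has type $Z$, $H^j(X,\mathcal O_X)=0$ for $j>0$, and $H^0(X,\omega_X^{-1})=0$.*

We use a standard observation twice. Let $\pi:\widetilde V\to V$ be the blow-up of a smooth projective variety of dimension at least two at a finite set $\Sigma$. Then
$$\operatorname{Def}(V,\Sigma)\to\operatorname{Def}(\widetilde V)\quad\text{is smooth.}\tag{1}$$
Indeed, the two problems are controlled by the cohomology of $I_\Sigma T_V$ and of $T_{\widetilde V}$, and $R\pi_*T_{\widetilde V}=I_\Sigma T_V$.

*Proof.* **Step 1: a marked point on a rigid configuration.** We may assume $Z$ affine. Introduce variables for the intermediate results in evaluating its equations, making copies of variables where necessary. Then $Z\subset\mathbb A^s_{\mathbb Z}$ is defined by equations
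$$x_a=0,\qquad x_a=1,\qquad x_a+x_b=x_c,\qquad x_ax_b=x_c,$$
with $a,b,c$ distinct. After adding free coordinates, we may assume that $s\geq3$ and that $z$ does not lie in the grid $\Gamma=\{0,1,\infty\}^s\subset V=(\mathbb P^1)^s$.

Let $(H_i)$ be the following list of divisors in $V$:

* the *frame divisors* $x_a=0$, $x_a=1$, $x_a=\infty$, for each $a$;
* for each equation of $Z$, the closure of its zero locus.

Let $\Sigma_i$ consist of the grid points that lie on $H_i$ over $\mathbb Z$, together with $z$ if $H_i$ is of the second kind.

Let $\pi:X_1\to V_k$ be the blow-up at $\Gamma\cup\{z\}$, with exceptional divisors $F_x$. Put
$$D_i=\pi^*H_i-\sum_{x\in\Sigma_i}F_x .$$
These are effective Cartier divisors. The construction works over $A$ for any lifting $z_A\in Z(A)$ of $z$. We claim that the resulting morphism from the functor of such liftings to $\operatorname{Def}(X_1;(D_i))$ is smooth.

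Consider a lifting to $A'$ of the object defined by $z_A$. By (1) and $H^1(T_V)=0$, its underlying scheme is the blow-up of $V_{A'}$ along liftings of the marked sections. Line bundles lift uniquely, since $H^1(\mathcal O_{X_1})=0$. So the lifting of $D_i$ is given by a form of the same multidegree as $H_i$ that vanishes along the sections indexed by $\Sigma_i$.

An element of $\mathrm{PGL}_2(A')^s$, trivial over $A$, puts the frame divisors in standard position. The grid sections are then standard too. They determine each remaining form up to a unit. This is clear for $x_a=0$ and $x_a=1$. For the trilinear forms, vanishing at the prescribed points of $\{0,\infty\}^3$ forces the absent monomials to remain absent. The ratios of the other coefficients are fixed by $(1,0,1)$ and $(0,1,1)$ for addition, and by $(1,1,1)$ for multiplication.

The section lifting $z_A$ therefore satisfies the equations of $Z$. This proves the claim, so $\operatorname{Def}(X_1;(D_i))$ has type $Z$.

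**Step 2: replacing the markings by modules.** We have $R\pi_*\mathcal O(-D_i)=\mathcal O_V(-H_i)$. This sheaf has no cohomology, since its multidegree contains a $-1$. Hence $H^1(\mathcal O_{D_i})=0$. The section $1$ thus extends along liftings of the sheaf $\mathcal O_{D_i}$, and
$$\operatorname{Def}(X_1;(D_i))\to\operatorname{Def}(X_1;(\mathcal O_{D_i}))$$
is smooth.

Choose a line bundle $M$ so ample that, for all $i$, the sheaf $\mathcal O_{D_i}\otimes M$ is globally generated and
$$H^1(\mathcal O_{D_i}\otimes M)=H^1(\mathcal O_{D_i}(D_i)\otimes M^{-1})=0 .$$
The second vanishing can be achieved because $D_i$ is Cohen–Macaulay of pure dimension at least two. Choose presentations
$$0\to E_i\to(M^{-1})^{\oplus r_i}\to\mathcal O_{D_i}\to0,\qquad r_i\ge2.\tag{2}$$
Each $E_i$ is locally free, and the first map is one half of a matrix factorization of the equation of $D_i$. Dualizing and twisting gives
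$$0\to\mathcal O^{\oplus r_i}\to E_i^\vee\otimes M^{-1}\to\mathcal O_{D_i}(D_i)\otimes M^{-1}\to0 ,$$
so $H^1(E_i^\vee\otimes M^{-1})=0$.

Consider deformations of $X_1$ together with $M$ and the sequences (2). The bundle $M$ always lifts, since $H^2(\mathcal O_{X_1})=0$. The forgetful morphism to $\operatorname{Def}(X_1;(\mathcal O_{D_i}))$ is smooth, because the surjections lift by $H^1(\mathcal O_{D_i}\otimes M)=0$.

The forgetful morphism to $\operatorname{Def}(X_1;(E_i))$ is also smooth. The injections lift by $H^1(E_i^\vee\otimes M^{-1})=0$, and a lifted map is injective with flat cokernel because it is injective on the special fibre. So $\operatorname{Def}(X_1;(E_i))$ has type $Z$.

**Step 3: absorbing the modules.** Let $\rho:X_2\to X_1$ be the fibre product of the bundles $\operatorname{Proj}\operatorname{Sym}E_i$. We claim that $\operatorname{Def}(X_1;(E_i))\to\operatorname{Def}(X_2)$ is smooth.

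Let $X_2'$ lift such a fibre product from $A$ to $A'$. Since $R\rho_*\mathcal O=\mathcal O$, the sheaf $\rho_*\mathcal O_{X_2'}$ defines a flat lifting $X_1'$. The tautological line bundles lift because $H^2(\mathcal O_{X_2})=0$. Their higher direct images vanish, so their direct images are liftings $E_i'$ of the given bundles. The natural map from $X_2'$ to the fibre product of the $\operatorname{Proj}\operatorname{Sym}E_i'$ is an isomorphism on the special fibre, hence an isomorphism. This proves the claim.

Finally, choose finitely many points of $X_2$ such that no nonzero anticanonical section vanishes at all of them. Let $X$ be their blow-up. Forgetting smooth marked points is smooth, so (1) shows that $\operatorname{Def}(X)$ has type $Z$. The cohomological conditions hold by construction. ∎

## 3. A Gorenstein cone

**Proposition 3.1.** *There is a standard graded Gorenstein algebra $B$ of dimension $n\geq3$, smooth away from the vertex, such that $a(B)=1$, $T^1(B)_{<0}=0$, and $\operatorname{Def}^{gr}(B)$ has type $Z$.*

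*Proof.* Take $X$ from Proposition 2.1 and write $K=\omega_X$. Let $L$ be a sufficiently high power of an ample bundle. Then $L$ and $L\otimes K^{-1}$ are very ample, and the section ring of $L$ is generated in degree one. By Serre vanishing and duality we may also assume
$$H^j(X,F\otimes L^i)=0\quad\text{for }0<j<n,\ i\ne0,\ F\in\{\mathcal O,K,K^{-1},T_X,T_X\otimes K\}.\tag{3}$$
For $F=\mathcal O$ and $F=K$ this holds for $i=0$ too.

Let $Y\in|L\otimes K^{-1}|$ be smooth, so that $\omega_Y=L|_Y$. The sequences
$$0\to K\otimes L^{i-1}\to L^i\to L^i|_Y\to0$$
show that restriction of sections is surjective, and that $H^j(Y,L^i)=0$ for $0<j<n-1$ and all $i$. Hence $B=\bigoplus_iH^0(Y,\omega_Y^i)$ is standard graded and Gorenstein of dimension $n$, with $a(B)=1$.

Each morphism in
$$\operatorname{Def}(X)\leftarrow\operatorname{Def}(X,Y)\to\operatorname{Def}(Y)\to\operatorname{Def}^{gr}(B)$$
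is smooth. For the first, use $H^2(\mathcal O_X)=H^1(\mathcal O_X(Y))=0$. For the second, use the sequence
$$0\to T_X(-Y)\to T_X(-\log Y)\to T_Y\to0$$
and the vanishing $H^2(T_X(-Y))=0$ from (3).

The third morphism takes the relative canonical ring. This is flat and commutes with base change because $H^1(\omega_Y^i)=0$ for all $i$. Let $B'$ be a graded lifting of the canonical ring of $Y_A$. Then $Y'=\operatorname{Proj}B'$ lifts $Y_A$. Since $H^1(\mathcal O_Y)=0$, the identification $\mathcal O(1)\cong\omega_{Y_A/A}$ extends to $Y'$. The resulting map from $B'$ to the canonical ring of $Y'$ is an isomorphism, as it is on the special fibre. So the third morphism is smooth, and $\operatorname{Def}^{gr}(B)$ has type $Z$.

Let $U$ be the punctured cone. Since $\operatorname{depth}B\geq2$, the space $T^1(B)$ embeds in $H^1(U,T_U)$ [S2]. There are exact sequences
$$H^1(Y,L^w)\to H^1(U,T_U)_w\to H^1(Y,T_Y\otimes L^w),$$
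$$H^0(Y,L^{w+1}\otimes K^{-1})\to H^1(Y,T_Y\otimes L^w)\to H^1(Y,T_X|_Y\otimes L^w).$$
Let $w<0$. We know that $H^1(Y,L^w)=0$. The group $H^1(Y,T_X|_Y\otimes L^w)$ vanishes by (3) and the restriction sequence. Also $H^0(X,L^{w+1}\otimes K^{-1})$ embeds in $H^0(X,K^{-1})=0$, and $H^1(X,L^w)=0$. Hence $H^0(Y,L^{w+1}\otimes K^{-1})=0$. It follows that $T^1(B)_w=0$. ∎

## 4. Adjoining quadrics

Fix $\delta\in\{0,1,2\}$.

**Proposition 4.1.** *There are a prime $m\neq\operatorname{char}k$, a standard graded polynomial ring $Q$, and a graded Gorenstein quotient $S=Q/I$ of dimension $\delta$, smooth away from the vertex, such that:*

1. *$\operatorname{Def}^{gr}(S)$ has type $Z$;*
2. *$\operatorname{Tor}_i^Q(S,k)$ lies in degrees $<m$ for $i\le3$;*
3. *$a(S)=(4-\delta)m$.*

*Proof.* Take $B$ from Proposition 3.1. Its singularity is isolated, so $T^j(B)$ has finite length for $j\ge1$. Choose $d\ge2$ with
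$$T^j(B)_w=0\qquad\text{for }2\le j\le n+1,\ w\le-d.\tag{4}$$
For $N\ge1$, adjoin variables $y_1,\dots,y_N$ of degree one. Choose general quadrics $q_1,\dots,q_N$ and general forms $g_1,\dots,g_{n-\delta}$ of degree $d$ in $B[y]$. Put
$$\widetilde B=B[y]/(q_1,\dots,q_N),\qquad S=\widetilde B/(g_1,\dots,g_{n-\delta}).$$
These forms are a regular sequence. So $S$ is Gorenstein of dimension $\delta$, with
$$a(S)=1+N+(n-\delta)d .$$
The quadrics have no common zero on the singular locus of $\operatorname{Proj}B[y]$, which is contained in $\operatorname{Proj}k[y]=\mathbb P^{N-1}$. By Bertini's theorem, $S$ is smooth away from the vertex.

Let $Q=\operatorname{Sym}(B_1)[y]$. Tensoring the minimal resolution of $B$ with the Koszul complex on lifts of the forms gives a free $Q$-resolution of $S$. Hence the degrees of $\operatorname{Tor}_i^Q(S,k)$ for $i\le3$ have a bound *independent of $N$*. Choose a large prime $m\ne\operatorname{char}k$ exceeding this bound, and put $N=(4-\delta)m-1-(n-\delta)d$. Then statements 2 and 3 hold.

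To prove statement 1, note that the quadrics form a regular sequence in $k[y]=B[y]/(B_+)$. So $\widetilde B$ is a finite free $B$-module, with a basis consisting of $1$ and elements of positive degree. The Koszul complex $G_\bullet$ of the $g_i$ on $\widetilde B$ is a free $B$-resolution of $S$ of length $n-\delta$.

The cone of $B\to S$ is represented by $G_\bullet/B$. Its term in homological degree $0$ is free on generators of positive degree. Its other terms are free on generators of degree at least $d$. The vanishing $T^1(B)_{<0}=0$ and (4) therefore give
$$\operatorname{Ext}^1_B(\mathbb L_B,G_\bullet/B)_0=0 .$$
Consequently
$$T^1(B)_0\twoheadrightarrow T^1(B,S)_0,\qquad T^2(B)_0\hookrightarrow T^2(B,S)_0.\tag{5}$$

Let $\mathcal F$ be the problem of graded deformations $B_A$ of $B$ together with homogeneous liftings of all the forms to $B_A[y]$. It is smooth over $\operatorname{Def}^{gr}(B)$. Taking the quotient by the forms defines a morphism $\mathcal F\to\operatorname{Def}^{gr}(S)$, which we claim is smooth.

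Let $S'$ be a graded lifting of such a quotient $S_A$. The obstructions to lifting $B_A$ and $S_A$ have the same image in $T^2(B,S)_0$. By the injectivity in (5), $B_A$ has a graded lifting $B'$. By the surjectivity in (5), we can change $B'$ so that the map $B_A\to S_A$ lifts to $B'\to S'$.

Lifting the $y_i$ gives a surjection $B'[y]\to S'$. Since $S'$ is flat, its kernel reduces to the kernel over $A$. So the forms lift to this kernel, and they generate it by Nakayama's lemma. This proves the claim and statement 1. ∎

## 5. The Veronese subring

For a graded module $N$, write $N^{(m)}=\bigoplus_iN_{im}$. In this section it keeps the original degrees.

**Proposition 5.1.** *Let $m$ be a prime invertible in $k$. Let $S=Q/I$ be a graded quotient of a standard graded polynomial ring such that $\operatorname{Tor}_i^Q(S,k)$ lies in degrees $\le m$ for $i\le3$. Put $R=S^{(m)}$. Then*
$$H_q(\mathbb L_{S/R})_e=0\qquad\text{for }q\in\{0,1,2\},\quad m\mid e,\quad e\ge(q+2)m .$$

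Put $P=Q^{(m)}$. For a graded $Q$-module $N$, define
$$c(N)=\operatorname{cone}\big(N^{(m)}\otimes^{\mathbf L}_PQ\to N\big).$$
This construction takes short exact sequences to exact triangles.

**Lemma 5.2.** *Let $s\in\mathbb Z$, and let $b$ be the least multiple of $m$ with $b\ge s$. Then $H_j(c(Q(-s)))$ lies in degrees $<b+jm$.*

*Proof.* We use induction on $j$, for all $s$ at once. The homology vanishes for $j<0$. Put $N=Q(-s)$. The quotient $N/N_{\ge b}$ is zero in degrees divisible by $m$. So $c(N/N_{\geq b})=N/N_{\ge b}$, which lies in degrees $<b$.

The module $N_{\ge b}$ is a shifted power of $Q_+$. It thus has a linear resolution, whose $i$-th term is a sum of copies of $Q(-b-i)$. We have $c(Q(-b))=0$. For $1\le i\le j$, induction places $H_{j-i}(c(Q(-b-i)))$ in degrees less than
$$b+\lceil i/m\rceil m+(j-i)m\le b+jm .$$
The spectral sequence of the resolution gives the same bound for $H_j(c(N_{\ge b}))$. The bound for $N$ follows. ∎

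*Proof of Proposition 5.1.* **Step 1: comparison of diagonals.** Let $E=Q\otimes_kQ$. For $\zeta\in\mu_m(k)$, let $Q_\zeta$ be $Q$ with the $E$-algebra structure $f\otimes g\mapsto\zeta^{\deg f}fg$. Let $C$ be the cone of the natural map of complexes of graded $E$-modules
$$Q\otimes^{\mathbf L}_PQ\to\prod_{\zeta}Q_\zeta .$$
As complexes of right $Q$-modules, both sides split into $m$ summands. On the left, split by the residue $i\in\{0,\dots,m-1\}$ of the degree of the first factor. On the right, use the basis formed by the vectors $(\zeta^i)_\zeta$. The cone of the $i$-th summand is $c(Q(i))(-i)$. Lemma 5.2 gives
$$H_j(C)_e=0\qquad\text{for }e\ge(j+1)m.\tag{6}$$

Regard $S$ as an $E$-module through the diagonal. The diagonal ideal of $Q$ is generated by the linear forms $x\otimes1-1\otimes x$, where $x$ runs over the variables. Tensoring their Koszul complex with the minimal $Q$-resolution of $S$ gives a free $E$-resolution of $S$. For $i\le3$, its $i$-th term is generated in degrees $\le im$. Together with (6), this gives
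$$H_q(C\otimes^{\mathbf L}_ES)_e=0\qquad\text{for }q\le3,\ e\ge(q+1)m.\tag{7}$$

The homology of $(Q\otimes_P^{\mathbf L}Q)\otimes_E^{\mathbf L}S=P\otimes^{\mathbf L}_{P\otimes P}S$ is the Hochschild homology $HH_*(P,S)$. The factor $\zeta=1$ of the target gives $HH_*(Q,S)$.

For $\zeta\ne1$, the complex $Q_\zeta\otimes^{\mathbf L}_ES$ is the Koszul complex on $S$ of the elements $(1-\zeta)x$. Its homology is $\operatorname{Tor}^Q_*(k,S)$, which vanishes in internal degrees $>m$ and homological degrees $\le3$. So (7) and the long exact sequence give:

* **(a)** the map $\Omega_P\otimes_PS\to\Omega_Q\otimes_QS$, which is the map on $HH_1$, is surjective in degrees $\ge2m$ and injective in degrees $\ge3m$;
* **(b)** the map $HH_2(P,S)\to HH_2(Q,S)=\Omega^2_Q\otimes_QS$ is injective in degrees $\ge4m$.

**Step 2: the complex $\mathbb L_{Q/P}\otimes_QS$.** A monomial two-form of degree $\ge4m$ is a wedge of two one-forms of degrees $\geq2m$. By (a), the map $\Omega^2_P\otimes S\to\Omega^2_Q\otimes S$ is surjective in degrees $\ge4m$. By (b), so is $\Omega_P^2\otimes S\to HH_2(P,S)$.

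Apply (F2) to $P\otimes P\to P$, whose cotangent complex is $\mathbb L_P[1]$. We obtain
$$H_1(\mathbb L_P\otimes_PS)_e=0\qquad\text{for }e\ge4m .$$
Combine this with (a) and the triangle $\mathbb L_P\otimes S\to\Omega_Q\otimes S\to\mathbb L_{Q/P}\otimes S$. The result is
$$H_q(\mathbb L_{Q/P}\otimes_QS)_e=0\qquad\text{for }q\le2,\ e\ge(q+2)m.\tag{8}$$

**Step 3: passing to the quotient.** By the transitivity triangles, the two maps
$$\mathbb L_{Q/P}\otimes_QS\to\mathbb L_{S/R},\qquad\mathbb L_{R/P}\otimes_RS\to\mathbb L_{S/Q}$$
have the same cone $\mathcal K$. In view of (8), it suffices to show that $H_q(\mathcal K)_e=0$ for $q\le2$, $m\mid e$ and $e\ge2m$. In such a degree, $(\mathbb L_{R/P}\otimes_RS)_e=(\mathbb L_{R/P})_e$.

Put $J=I^{(m)}$, so that $R=P/J$. The map
$$(J\otimes_PJ)_e\to(I\otimes_QI)_e$$
is surjective. Indeed, the target is spanned by elements $h\,f\otimes g$, where $h$ is a monomial and $f,g$ are generators of $I$ of degree $\le m$. Factor $h=h_1h_2$ with $\deg(h_1f)=m$. Then $h_1f\otimes h_2g$ lies in the source.

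It follows that $(J^2)_e=(I^2)_e$, so $H_1(\mathbb L_{R/P})_e\cong H_1(\mathbb L_{S/Q})_e$. Since $P\subset Q$, it also follows that
$$\operatorname{Tor}_2^P(R,R)=\ker(J\otimes_PJ\to P)\ \longrightarrow\ \ker(I\otimes_QI\to Q)=\operatorname{Tor}_2^Q(S,S)$$
is surjective in degree $e$. By (F2), $H_2(\mathbb L_{R/P})_e\to H_2(\mathbb L_{S/Q})_e$ is surjective. Both complexes have $H_0=0$. Hence $H_q(\mathcal K)_e=0$ for $q\le2$. ∎

**Proposition 5.3.** *Take $S$ and $m$ from Proposition 4.1. Let $R=S^{(m)}$, regraded by $R_i=S_{im}$. Then $R$ is standard graded Gorenstein of dimension $\delta$ and smooth away from the vertex. Moreover $a(R)=4-\delta$, $T^1(R)_{<0}=0$, and $\operatorname{Def}^{gr}(R)$ has type $Z$.*

*Proof.* The ring $R$ is Cohen–Macaulay with $\omega_R=\omega_S^{(m)}$ [GW]. This gives the Gorenstein property and the value of $a(R)$. For $x\in S_1$, the ring $S_x$ is obtained from $R_{x^m}$ by adjoining an $m$-th root of the unit $x^m$. So $R\to S$ is finite étale away from the vertex, and $R$ is smooth there.

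For the rest of this proof we use the original degrees. The homology modules of $\mathbb L_{S/R}$ have finite length. By (F3),
$$\operatorname{Ext}^2_S(\mathbb L_{S/R},S)_w\cong\big(H_{2-\delta}(\mathbb L_{S/R})_{(4-\delta)m-w}\big)^* .$$
Proposition 5.1 with $q=2-\delta$ gives
$$\operatorname{Ext}^2_S(\mathbb L_{S/R},S)_w=0\qquad\text{for }w\le0,\ m\mid w.\tag{9}$$

Let $S_A$ be a graded deformation of $S$, and let $R'$ be a graded lifting of $S_A^{(m)}$. By (F1) and (9) with $w=0$, the algebra $S_A$ lifts to an $A'$-flat graded $R'$-algebra $S'$. The map $R'\to S'^{(m)}$ is an isomorphism, since it is one on the special fibre. So $\operatorname{Def}^{gr}(S)\to\operatorname{Def}^{gr}(R)$ is smooth, and $\operatorname{Def}^{gr}(R)$ has type $Z$.

For $m\mid w$ we have $T^1(R)_w=T^1(R,S)_w$ and an exact sequence
$$T^1(S)_w\to T^1(R,S)_w\to\operatorname{Ext}^2_S(\mathbb L_{S/R},S)_w .$$
Let $w\le-m$. The left term is a quotient of $\operatorname{Hom}_Q(I,S)_w$, which vanishes because $I$ is generated in degrees $<m$. The right term vanishes by (9). So $T^1(R)_w=0$. ∎

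## 6. From graded deformations to all deformations

The Theorem follows from Proposition 5.3 and the next statement.

**Proposition 6.1.** *Let $R$ be standard graded Gorenstein of dimension $\delta\le2$ and smooth away from the vertex. Suppose that $a(R)=4-\delta$ and $T^1(R)_{<0}=0$. Then the hull $\mathcal H$ of $\operatorname{Def}(R)$ is a power series ring over the hull of $\operatorname{Def}^{gr}(R)$.*

*Proof.* **Step 1: a pointed normal form.** As in [K, §2], we construct a normal form by induction over small extensions. Write $R=k[t_1,\dots,t_\nu]/\mathfrak b$ with $\nu=\dim_k R_1$. Let $f$ be a row of homogeneous generators of $\mathfrak b$, and let $r$ be a homogeneous matrix of generating relations.

Deformations over $A$ are the algebras $R_A=A[t]/(f_A)$, where $(f_A,r_A)$ lifts $(f,r)$ and $f_Ar_A=0$ [A2]. The *weight* of a term in one of these matrices is its $t$-degree minus the degree prescribed for that entry. Call the pair *centred* if only weights $\ge0$ occur. In that case $t=0$ is a section, and the weight zero parts of the pair define a graded deformation $\operatorname{gr}R_A$.

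Lift a centred pair to matrices $(f',r')$ over $A'$ with weights $\geq0$. Then $f'r'=\varepsilon o$, where $o$ has weights $\geq 0$. Changing the matrices by $(\varepsilon g,\varepsilon h)$ changes $o$ by $gr+fh$. The class $[o]\in T^2(R)$ is the obstruction to lifting $R_A$. Its weight zero component is the obstruction to lifting $\operatorname{gr}R_A$.

If $[o]=0$, we can cancel $o$ using $g,h$ of weights $\ge0$, and so obtain a centred lifting. Every other lifting differs from this one by an element of $T^1(R)=T^1(R)_{\geq0}$. It can therefore also be represented by a centred lifting of the pair.

By induction, the formal versal family over $\mathcal H$ is represented by a compatible system of centred pairs. Their weight zero parts define a morphism
$$\gamma:\operatorname{Spf}\mathcal H\to\operatorname{Def}^{gr}(R).$$
Its tangent map is the surjection $T^1(R)\to T^1(R)_0$. We will prove:

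$(*)$ *If $R_A$ is given by a centred pair and $\operatorname{gr}R_A$ has a graded lifting to $A'$, then $R_A$ lifts to $A'$.*

This implies that $\gamma$ is smooth, and hence the proposition. Indeed, suppose we are given $\mathcal H\to A$ and a lifting of its image under $\gamma$. By $(*)$ and versality, the map lifts to $\mathcal H\to A'$. By surjectivity on tangent spaces, we can adjust this map so that it induces the given graded lifting.

**Step 2: proof of $(*)$ for $\delta=1,2$.** It suffices to show that $T^2(R)_w=0$ for $w>0$. The modules $H_j(\mathbb L_R)$ have finite length for $j\ge1$. We apply (F3) to the spectral sequence $\operatorname{Ext}^i_R(H_j(\mathbb L_R),R)\Rightarrow T^{i+j}(R)$.

If $\delta=2$, the only contribution to $T^2(R)_w$ is dual to $H^0_{R_+}(\Omega_R)_{2-w}$. The module $\Omega_R$ vanishes in degrees $\le0$. The Euler map $\Omega_R\to R$, $dt_i\mapsto t_i$, is injective in degree one, and $H^0_{R_+}(R)=0$. So the contribution vanishes for $w>0$.

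If $\delta=1$, the only contribution is dual to $H_1(\mathbb L_R)_{3-w}$, where
$$H_1(\mathbb L_R)=\ker\Big(\mathfrak b/\mathfrak b^2\to\bigoplus_iR\,dt_i\Big).$$
A nonzero element of degree $\le2$ would be a nonzero quadric in $\mathfrak b$ whose partial derivatives all vanish. This forces characteristic two, and the quadric is then the square of a linear form. That is impossible, since $R$ is reduced and $\mathfrak b_1=0$.

**Step 3: proof of $(*)$ for $\delta=0$.** Now $R$ has socle degree four. Let $\mathfrak n=(t)\subset R_A$ be the ideal of the section. The natural surjection
$$\operatorname{gr}R_A\to\bigoplus_i\mathfrak n^i/\mathfrak n^{i+1}$$
is an isomorphism, because both sides have the same length. Hence $\mathfrak n^5=0$, and $\mathfrak n^4$ is a free direct summand of rank one of the $A$-module $R_A$.

Let $G$ be a graded lifting of $\operatorname{gr}R_A$. Write $G=\mathcal T/\mathfrak c$, where $\mathcal T=A'[t]/(t)^5$. Then $\mathfrak c_0=\mathfrak c_1=0$. Choose an isomorphism $\lambda_4:G_4\to A'$. Its reduction identifies $\mathfrak n^4$ with $A$, and we extend this to an $A$-linear functional $\lambda_A:R_A\to A$.

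View $\lambda_A$ as a functional on $\mathcal T\otimes_{A'}A$. Lift it to $\lambda:\mathcal T\to A'$ with degree four part induced by $\lambda_4$, and put $\beta(x,y)=\lambda(xy)$.

Let $U\subset\mathcal T$ be the $A'$-span of a set of monomials forming a basis of $R$. Then $\mathcal T=U\oplus\mathfrak c$. The pairings $G_j\times G_{4-j}\to A'$ are perfect, since $R$ is Gorenstein. So the matrix of $\beta|_U$ is block antitriangular and invertible, and $\mathcal T=U\oplus U^\perp$.

For $x\in\mathfrak c_i$, let $u_x$ be its orthogonal projection to $U$. The elements $x-u_x$ span $U^\perp$. Since $x$ is orthogonal to $U_{\ge4-i}$, so is $u_x$. If the lowest nonzero component of $u_x$ had degree $j\le i$, then $u_x$ would pair nontrivially with $U_{4-j}$. Hence $u_x\in(t)^{i+1}$.

Let $x\in\mathfrak c_i$ and $y\in\mathfrak c_j$ be nonzero, so that $i,j\ge2$. Since $(t)^5=0$, we get
$$\beta(x-u_x,\,y-u_y)=\lambda(xy)=0 .$$
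The last equality holds because $xy$ is zero unless $i=j=2$, in which case $xy\in\mathfrak c_4$.

Thus $U^\perp$ is the radical of $\beta$, and so it is an ideal. The algebra $R'=\mathcal T/U^\perp$ is free over $A'$. Over $A$, the ideal defining $R_A$ is contained in $U^\perp\otimes A$, because $\lambda_A$ factors through $R_A$. Both are complements of $U\otimes A$, so they are equal. Hence $R'$ lifts $R_A$.

This proves $(*)$, the proposition, and the Theorem. ∎

## 7. Proof of the Corollary

Given a pointed scheme of finite type over $\mathbb Z$, take $k$ to be an algebraic closure of the residue field at its point, and apply the Theorem. Since the singularity of $R$ is isolated, $\operatorname{Def}(R)$ is also the deformation functor of its completed local ring at the vertex.

**1.** For $\delta=2$, the ring $R$ is normal by Serre's criterion.

**2.** For $\delta=1$, the ring $R$ is reduced and defines a union of lines. So $R\subset\prod_{i=1}^bk[\tau_i]$, with equality in large degrees. Choose $b$ points of $\mathbb P^1$ with local parameters $\tau_i$. Identify these points, and declare a function regular at the resulting point if its expansions lie in $\widehat R$. This is a condition on finite jets. It defines an integral projective curve $C$ whose only singularity is $\widehat R$.

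The morphism $\operatorname{Def}(C)\to\operatorname{Def}(R)$ is smooth, because the local-to-global obstruction groups $H^1(C,\mathcal T^1_C)$ and $H^2(C,T_C)$ vanish. So $\operatorname{Def}(C)$ has type $Z$.

Now take $Z=\operatorname{Spec}\mathbb Z/p^e$. After adjoining variables, the hull of $C$ becomes a power series ring over $W_e(k)$. The hull is therefore killed by $p^e$ and admits a map to $W_e(k)$. This gives the lifting statement.

**3.** For $\delta=0$, the Hilbert function of $R$ is $(1,\nu,h,\nu,1)$. Let $\mathrm{Hilb}=\operatorname{Hilb}^{\dim_kR}(\mathbb A^\nu_{\mathbb Z})$. Embedded deformations are smooth over abstract ones. So the complete local rings of $\mathrm{Hilb}_\Lambda\times\mathbb A^i$ at $([R],0)$ and of $Z_\Lambda\times\mathbb A^j$ at $(z,0)$ are isomorphic over $\Lambda$, for some $i,j$.

By Artin approximation [A1, Corollary 2.6], these points have a common étale neighbourhood. The map $\mathbb Z\to\Lambda$ is regular, so by the Néron–Popescu theorem $\Lambda$ is a filtered colimit of smooth $\mathbb Z$-algebras. The neighbourhood and its two étale maps descend to one of these algebras. We obtain a pointed scheme of finite type over $\mathbb Z$ that is smooth over both $(\mathrm{Hilb},[R])$ and $(Z,z)$. ∎
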